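\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PSLR}{\mathrm{PSL}_2(\RR)}
\newcommand{\PSLZ}{\mathrm{PSL}_2(\ZZ)}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\nb}{\bar{\mathbf{n}}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\alt}[1]{\langle #1\rangle}

\title[The circle problem with centre at a cusp]{A power saving in the hyperbolic circle problem with centre at a cusp}
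\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a subgroup of finite index in $\PSLZ$, congruence or not. If the centre in the hyperbolic circle problem is moved to the cusp $\infty$, one is led to count the points of an orbit $\Gamma z$ having imaginary part at least $1/X$ and real part in a given interval. The spectral method stops at the error term $X^{2/3}$, as it does for a finite centre. We prove the error term $X^{\frac23-\frac1{102}+\epsilon}$, unconditionally and for every point $z$. This also gives the same exponent for the discrepancy of the roots of $\nu^2\equiv d\pmod c$ with $d<0$, and the exponent $\frac8{51}<\frac16$ for the corresponding sums of Sali\'e sums.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main result.}
Write $\rho$ for the hyperbolic distance on the upper half plane $\HH$, and put $d\mu=y^{-2}dx\,dy$. Given a finite volume Fuchsian group $\Gamma$ and $z,w\in\HH$, the hyperbolic circle problem asks for the number of $\gamma\in\Gamma$ with $2\cosh\rho(\gamma z,w)\le X$. Selberg found an asymptotic formula with error $O(X^{2/3})$, see \cite[Theorem 12.1]{I1}, and the true exponent is expected to be $\frac12+\epsilon$.

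For $\Gamma=\PSLZ$ and $z=w$, Bir\'o \cite{B1} obtained the exponent $\frac9{14}+\epsilon$ in the local square mean over $z$. In \cite{B2} he lowered it further, assuming a conjecture of Linnik--Selberg type for Sali\'e sums. Chatzakos and Dimakis \cite{CD} reached $\frac12+\epsilon$ for cocompact groups and almost all pairs $z,w$. At Heegner points of different discriminants a power of $\log X$ was saved in \cite{CCLR}. None of these results lowers the exponent $\frac23$ at a prescribed point.

We shall lower it at every point in the case where the centre is a cusp. As $y\to\infty$, the discs with centre $iy$ whose boundary passes through $i/X$ exhaust the region $\im\zeta>1/X$, and their sectors become vertical strips. So let $\infty$ be a cusp of $\Gamma$, and for a bounded interval $I$ define
\[
N_I(z,X):=\left|\left\{\gamma\in\Gamma:\ \re\gamma z\in I,\ \im\gamma z\ge 1/X\right\}\right|.
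\]
Good \cite[Theorem 4]{G} treated this problem together with the circle problem. He obtained the error term $O(X^{2/3})$ for the count over a full period and for the associated Weyl sums of fixed frequency. For applications and for general intervals see \cite{RR} and \cite{HN}. Voskou \cite{V} shows that the error for a full period is $O(X^{1/2+\epsilon})$ for almost every $z$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a subgroup of finite index in $\PSLZ$ and let $\Omega\subset\HH$ be compact. Let $u_j$ run over an orthonormal basis of the Laplace eigenfunctions in $L^2(\Gamma\backslash\HH)$ with eigenvalue $s_j(1-s_j)$, $\frac12<s_j<1$. Then for every $z\in\Omega$, every interval $I$ of length at most $2$, and all $X\ge2$, $\epsilon>0$ we have
\begin{equation}\label{main}
N_I(z,X)=\frac{|I|X}{\mu(\Gamma\backslash\HH)}+\sum_jc_j(I)u_j(z)X^{s_j}+O_{\Gamma,\Omega,\epsilon}\left(X^{\frac{67}{102}+\epsilon}\right).
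\end{equation}
The coefficients $c_j(I)=O_\Gamma(1)$ do not depend on $z$ and $X$.
\end{theorem}

Note that $\frac{67}{102}=\frac23-\frac1{102}$. No arithmetic or Diophantine property of $z$ is assumed. For the application to quadratic irrational $z$, put $e(t)=e^{2\pi it}$, and for odd $c>0$ let
\[
T(m,n;c)=\sum_{a\bmod c,\ \gcd(a,c)=1}\left(\frac ac\right)e\left(\frac{m\overline a+na}c\right)
\]
be the Sali\'e sum, where $a\overline a\equiv1\pmod c$.

\begin{corollary}\label{cor}
Fix integers $L\ge1$ and $r$.

{\rm (i)} Fix an integer $d<0$. There is a constant $C_0\ge0$ such that, uniformly for intervals $I\subseteq[0,1)$, the number of pairs of integers $(c,\nu)$ with
\[
1\le c\le X,\quad c\equiv r\!\!\pmod L,\quad \nu^2\equiv d\!\!\pmod c,\quad \nu/c\in I
\]
is $C_0|I|X+O(X^{\frac{67}{102}+\epsilon})$.

{\rm (ii)} Fix integers $m,n$ with $mn<0$. If $4n\mid L$ and $\gcd(r,L)=1$, then
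\[
\sum_{c\le X,\ c\equiv r\ (\mathrm{mod}\ L)}\frac{T(m,n;c)}c\ll X^{\frac8{51}+\epsilon}.
\]
\end{corollary}

\begin{remark}
For the Weyl sums belonging to (i), Hooley \cite{Ho} obtained the exponent $\frac34$, and Bykovskii \cite{By} and Hejhal \cite{He} obtained $\frac23$. In (ii) the latter corresponds to the exponent $\frac16$, familiar from Kuznetsov's bound for sums of Kloosterman sums \cite{Ku}, \cite{GS}. Part (ii) concerns a sharp cut-off and fixed $m,n$, and it does not imply the conjecture in \cite{B2}.
\end{remark}

\begin{remark}
We do not improve Selberg's bound for a finite centre $w$, nor the local square mean estimates of \cite{B1}, \cite{B2}. The condition $\im\gamma z\ge1/X$ involves only the bottom row of $\gamma$, which lies in the lattice $\ZZ^2$, and our proof applies the Poisson formula on this lattice. We have no substitute for this step when the centre is finite.
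\end{remark}

\begin{remark}
If $\Gamma=\PSLZ$ and $I=[0,1)$, then $N_I(z,X)$ counts primitive lattice points in an ellipse, and an error term $O(X^{1/2})$ is classical. The substance of Theorem \ref{thm:main} lies in general intervals, where the cusp forms contribute, and in noncongruence groups.
\end{remark}

\begin{remark}
An arithmetic Fuchsian group with a cusp at $\infty$ becomes commensurable with $\PSLZ$ after conjugation by an affine map. Its orbits are then finite unions of orbits of a finite index subgroup of $\PSLZ$. Hence the exponent $\frac{67}{102}$ holds at every cusp of every arithmetic Fuchsian group.
\end{remark}

\subsection{Outline of the proof.}
We split the cut-off at height $1/X$ into smooth pieces of frequency $T$. Such a piece contributes at most about $X^{1/2}T^{1/2}$ by spectral theory, and at most about $X/T$ by counting. The two bounds meet at $T=X^{1/3}$, which is the source of the exponent $\frac23$. We need a new estimate for $X^{16/51}\le T\le X^{35/102}$.

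In this range we bound the piece by a square integral along a closed horocycle. As in \cite{B1}, and as in pair correlation problems \cite{KK}, the square integral is a sum over pairs of group elements. We write the pairs as $(\gamma,\gamma\sigma)$ and apply the Poisson formula to the bottom row of $\gamma$. This is a geometric form of the Rankin--Selberg functional equation. The result is a bilinear sum over pairs of orbit points $x+iy$, $x'+iy'$, with a phase proportional to
\[
\frac{\sqrt y\pm\sqrt{y'}}{x-x'}.
\]
The large sieve applied to this sum would only return the spectral bound.

To do better we use a fourth moment and two spacing problems, following the pattern of Bombieri and Iwaniec \cite{BI}. The main problem is to count quadruples of orbit points which nearly form a parallelogram in the coordinates $(x,\sqrt y)$. We cannot do this in an individual window. But the windows lie along a closed horocycle, and after thickening it (Margulis' device, see \cite{EM}) we may average over $\PSLR/\PSLZ$. There we can move each window by the opposite horocycle flow. This flow destroys a nondegenerate parallelogram, whatever the point $z$ is.

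\section{Reduction to a square integral}

\subsection{Notation.}
Let $G=\PSLR$ and $\Gamma_1=\PSLZ$, and let $\Gamma_\infty$ be the group of translations in $\Gamma_1$. Define elements of $G$ by
\[
\nn_t\zeta=\zeta+t,\qquad \ba_s\zeta=s\zeta,\qquad \nb_u\zeta=\frac\zeta{1+u\zeta}.
\]
Fix an integer $h\ge1$ such that $\nn_h$ lies in every conjugate of $\Gamma$ in $\Gamma_1$. For $\gamma\in\Gamma_1$ write $\gamma z=x_\gamma+iy_\gamma$ and $r_\gamma=y_\gamma^{-1/2}$. Orbit points are always indexed by group elements, so they are counted with multiplicity.

We take $\epsilon$ small and $X$ large, and put $R=X^{1/2}$, $K=X^\epsilon$. Implied constants may depend on $\Gamma,\Omega,\epsilon$. The notation $A\lesssim B$ means $A\ll K^cB$ with an absolute constant $c$. A quantity is \emph{negligible} if it is $O_A(X^{-A})$ for every $A$. By taking a difference of two intervals we may assume that $1\le|I|\le2$.

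For $v=(c,d)\in\RR^2$ and $\zeta\in\HH$ let $Q_\zeta(v)=|c\zeta+d|^2/\im\zeta$. Then $Q_{g\zeta}(v)=Q_\zeta(vg)$, and $\im g\zeta=1/Q_\zeta(v)$ if $v$ is the bottom row of $g$. If $x+iy$ and $x'+iy'$ are at distance $2\log\lambda$, then
\begin{equation}\label{dist}
(\lambda-\lambda^{-1})^2yy'=(x-x')^2+(y-y')^2.
\end{equation}
For $\sigma\in\Gamma_1$ put $\lambda_\sigma=e^{\rho(z,\sigma z)/2}$.

\begin{lemma}\label{lem:spacing}
We have $y_\gamma\ll1$ for $\gamma\in\Gamma_1$, and there are $O(\Lambda^2)$ elements $\sigma\in\Gamma_1$ with $\lambda_\sigma\le\Lambda$. Uniformly in $g\in G$, there are $O(1+w/Y)$ points of $g\Gamma_1z$ with imaginary part $\asymp Y$ and real part in a given interval of length $w$.
\end{lemma}

\begin{proof}
The first statement holds since $Q_z(v)\asymp|v|^2$. By discreteness and the compactness of $\Omega$, any disc of radius $1$ contains $O(1)$ points of $g\Gamma_1z$. The other statements follow by covering with such discs.
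\end{proof}

\subsection{The low frequencies.}
Fix an even real Schwartz function $p$ whose Fourier transform is $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $P(t)=\int_t^\infty p$ and
\[
\mathcal N_T(R):=\sum_{\gamma\in\Gamma,\ x_\gamma\in I}P\bigl(T(r_\gamma/R-1)\bigr).
\]
The next lemma is the spectral bound. Its proof is a variant of the resolvent argument of \cite{GS} which allows a sharp condition on the real part.

\begin{lemma}\label{lem:low}
For $X^{1/4}\le T\le X$ we have
\[
\mathcal N_T(R)=\mathcal M(X)+O(X^{1/2+\epsilon}T^{1/2}),
\]
where $\mathcal M(X)$ is a main term of the form given in \eqref{main}, independent of $T$.
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be the endpoints of $I$, and let $\pi\omega(\zeta)$ be the angle under which $I$ is seen from $\zeta=x+iy$. The function $\omega$ is harmonic, $\int_\RR\omega\,dx=|I|$, and
\[
\mathcal E(\zeta):=\sin\pi\omega(\zeta)=\frac{y|I|}{|\zeta-\alpha||\zeta-\beta|}=\pi y|\nabla\omega(\zeta)|.
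\]
Let $y\le\frac12$. Then $\omega\le\frac12$ for $x\notin I$ and $\omega\ge\frac13$ for $x\in I$, so $\omega-1_I(x)\ll\mathcal E$. For $Y\le\frac14$ divide the strip $Y\le y\le2Y$ into squares of side $Y$. The maxima of $\mathcal E$ on these squares have sum $O(\log(1/Y))$.

Put $\omega_0=\chi(y)\omega$, where $\chi$ is smooth, equal to $1$ for $y\le\frac14$ and to $0$ for $y\ge\frac12$. By Lemma \ref{lem:spacing}, replacing $1_I(x_\gamma)$ by $\omega_0(\gamma z)$ changes $\mathcal N_T(R)$ by $O(\log^2X)$. Mellin inversion then gives
\begin{equation}\label{mellin}
\mathcal N_T(R)=\frac1{2\pi i}\int_{(3)}U(z,s)X^s\,\tilde p_T(s)\frac{ds}s+O(\log^2X),
\end{equation}
where
\[
U(\zeta,s)=\sum_{\gamma\in\Gamma}(\im\gamma\zeta)^s\omega_0(\gamma\zeta),\qquad
\tilde p_T(s)=T\int_0^\infty p(T(u-1))u^{2s}du.
\]
For $\frac12\le\re s\le3$ we have $\tilde p_T(s)\ll_A(1+|s|/T)^{-A}$ by partial integration. For fixed $s$ the difference $\tilde p_T(s)-1$ is negligible, because the moments of $p$ of positive order vanish.

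Let $\mathcal D=y^2(\partial_x^2+\partial_y^2)$. The function $U_1:=(\mathcal D+s(1-s))U$ is the sum over $\Gamma$ of the translates of
\[
2sy^{s+1}\partial_y\omega_0+y^s\mathcal D\omega_0\ll|s|y^{\re s}\mathcal E(\zeta),
\]
and this function vanishes for $y\ge\frac12$. A point of height $\asymp Y$ has height $O(1/Y)$ in the standard fundamental domain of $\Gamma_1$. So each of the above squares contains $O(1/Y)$ points of any $\Gamma$-orbit. The part of $U_1$ coming from the strip $Y\le y\le 2Y$ therefore has supremum $\ll|s|Y^{\re s-1}\log(1/Y)$, and its $L^1$-norm on $\Gamma\backslash\HH$ is $\ll|s|Y^{\re s}\log(1/Y)$. Its $L^2$-norm is at most the geometric mean of these. Summing over dyadic $Y$, we see that $U_1$ is an $L^2$-valued holomorphic function for $\re s>\frac12$, with
\[
\|U_1(\cdot,s)\|_2\ll|s|\qquad(\tfrac12+\epsilon\le\re s\le3).
\]
In the same way $U(\cdot,s)\in L^2$ for $\re s>2$, so there $U=(\mathcal D+s(1-s))^{-1}U_1$.

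Let $d\nu_z(\lambda)$ be the spectral measure of $-\mathcal D$ at $z$. Each eigenfunction $u$ contributes a mass $|u(z)|^2$ to it, and each Eisenstein series contributes $\frac1{4\pi}|E_{\mathfrak a}(z,\frac12+it)|^2dt$. The local Weyl law \cite[Proposition 7.2]{I1} states that $\nu_z([0,B^2])\ll B^2$ for $B\ge1$. Hence the spectral expansion of the resolvent converges pointwise, and it continues $U(z,s)$ to $\re s>\frac12$, with
\[
|U(z,s)|^2\ll|s|^2\int\frac{d\nu_z(\lambda)}{|s(1-s)-\lambda|^2}.
\]
The only possible poles are simple ones at $1$ and at the $s_j$. The component of $U$ along the constants is $|I|\mu(\Gamma\backslash\HH)^{-1}\int_0^\infty\chi(y)y^{s-2}dy$, so the residue at $1$ is $|I|/\mu(\Gamma\backslash\HH)$. The eigenfunction $u_j$ gives the residue $\alt{U_1(\cdot,s_j),u_j}u_j(z)/(1-2s_j)$.

Move the line in \eqref{mellin} to $s=\frac12+\epsilon+it$, where $\epsilon$ is so small that all $s_j$ exceed $\frac12+2\epsilon$. The residues give $\mathcal M(X)$ with a negligible error. For $\lambda=\frac14+\tau^2$ we have
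\[
|s(1-s)-\lambda|=|\epsilon+i(t-\tau)||\epsilon+i(t+\tau)|.
\]
The integral of its inverse square over $B\le|t|\le2B$ is $O(B^{-2})$ if $|\tau|\le4B$, and $O(B|\tau|^{-4})$ otherwise. The local Weyl law now gives $\int_{|t|\le B}|U(z,s)|^2dt\ll B^2$ for $B\ge1$. By Cauchy's inequality the new integral is $O(X^{1/2+\epsilon}T^{1/2})$.
\end{proof}

\subsection{The high frequencies.}
In this subsection and in Section \ref{sec:3} we assume that
\begin{equation}\label{range}
X^{16/51}\le T\le X^{35/102},
\end{equation}
and we put $N=X^{35/51}/T$, $H=X/N$. Then
\begin{equation}\label{Nrange}
T\le N\le T^{19/16},\qquad X/T^2\le N\le X^{19/51}.
\end{equation}
The function $\psi(t)=P(2t)-P(t)$ is a real Schwartz function, and $\hat\psi(t)$ vanishes unless $1\le|t|\le4$. Let $\Psi(r)=\psi(T(r/R-1))$. Let $\Psi_0(r)=\Psi(r)$ if $|r/R-1|\le K/T$, and $\Psi_0(r)=0$ otherwise.

Fix a smooth even function $\phi\ge0$ with integral $1$, supported in $[-\frac12,\frac12]$, and put $\Phi=\phi*\phi$. For $v\ne0$ let $D(\sigma,v)=|\re gz-\re g\sigma z|$, where $g\in G$ is any element with bottom row $v$. Define
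\begin{equation}\label{Vdef}
\mathcal V:=\sum_{\sigma\in\Gamma}\ \sum_{0\ne v\in\ZZ^2}\Phi\bigl(HD(\sigma,v)\bigr)\Psi_0\bigl(Q_z(v)^{1/2}\bigr)\Psi_0\bigl(Q_{\sigma z}(v)^{1/2}\bigr).
\end{equation}

\begin{lemma}\label{lem:square}
We have $\mathcal V\ge0$ and $\mathcal N_{2T}(R)-\mathcal N_T(R)\ll N+(H\mathcal V)^{1/2}$.
\end{lemma}

\begin{proof}
For an integer $j\ge1$ and a coset $\mathcal C\in\Gamma_1/\Gamma$ define the $h$-periodic function
\[
F_{j,\mathcal C}(x)=\sum_{\gamma\in\mathcal C}\phi\bigl(Hj^{-2}(x-x_\gamma)\bigr)\Psi_0(jr_\gamma).
\]
Up to a negligible error, $\mathcal N_{2T}(R)-\mathcal N_T(R)$ is the sum of $\Psi_0(r_\gamma)$ over $\gamma\in\Gamma$ with $x_\gamma\in I$. This sum differs from $H\int_IF_{1,\Gamma}$ only through points within $1/H$ of an endpoint of $I$. By Lemma \ref{lem:spacing} there are $O(N)$ such points.

Every nonzero $v\in\ZZ^2$ is, up to sign, the bottom row of $\ba_{j^{-2}}\gamma$ for a unique $j\ge1$ and a unique $\gamma\in\Gamma_\infty\backslash\Gamma_1$. Opening the squares and writing the pairs as $(\gamma,\gamma\sigma)$, we find that
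\[
\mathcal V=\frac2h\sum_{j\ge1}\ \sum_{\mathcal C}\frac H{j^2}\int_0^hF_{j,\mathcal C}(x)^2dx.
\]
Keep only the term $j=1$, $\mathcal C=\Gamma$, and apply Cauchy's inequality.
\end{proof}

Section \ref{sec:3} is devoted to the following estimate.

\begin{proposition}\label{prop}
In the range \eqref{range} we have $\mathcal V\lesssim X/T$.
\end{proposition}

\subsection{Deduction of the theorem and the corollary.}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $HX/T=X^{67/51}$. So Lemma \ref{lem:square} and Proposition \ref{prop} give $\mathcal N_{2T}(R)-\mathcal N_T(R)\lesssim X^{67/102}$. For $T\asymp X^{16/51}$ the error in Lemma \ref{lem:low} is also $\lesssim X^{67/102}$. Summing dyadically we get
\begin{equation}\label{smoothed}
\mathcal N_T(R)-\mathcal M(R^2)\lesssim X^{67/102}
\end{equation}
throughout the range \eqref{range}.

Let $\mathcal N(r)=N_I(z,r^2)$ for $r>0$ and $\mathcal N(r)=0$ for $r\le 0$. This function is nondecreasing and $\ll1+r^2$. Put $\ell_0=2RX^{-35/102}$, and write $f_\ell(r)=\ell^{-1}f(r/\ell)$ for any function $f$. Then $(\mathcal N*p_{\ell_0})(r)=\mathcal N_{r/\ell_0}(r)$ for $r>0$.

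Since $\hat p=1$ on $[-1,1]$, we have $\phi_{K\ell_0}*p_{\ell_0}-\phi_{K\ell_0}=q_{\ell_0}$ with a function $q$ whose Schwartz seminorms are all negligible. Applying \eqref{smoothed} with $R$ replaced by nearby values, we obtain
\[
(\mathcal N*\phi_{K\ell_0})(R\pm K\ell_0)-\mathcal M(X)\lesssim X^{67/102}+R\ell_0\ll X^{67/102}.
\]
By monotonicity $\mathcal N(R)$ lies between these two convolutions. As $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The numbers $(\nu+\sqrt d)/c$ with $c\ge1$ and $c\mid\nu^2-d$ are the roots in $\HH$ of the positive integral forms $[c,-2\nu,(\nu^2-d)/c]$ of discriminant $4d$. Those with $c\equiv r\pmod L$ form a finite union of orbits of the principal congruence subgroup of level $L$. For this group $s_j\le\frac12+\frac7{64}<\frac{67}{102}$ by \cite{KS}. Hence (i) follows from Theorem \ref{thm:main}.

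By (i) and partial summation, the sum of $e(2\nu/c)$ over all the pairs with $0\le\nu<c\le X$ is $O(X^{67/102+\epsilon})$. If $\gcd(c,2n)=1$, then by \cite[Lemma 4.9]{I2}
\[
T(m,n;c)=\epsilon_c\left(\frac nc\right)\sqrt c\sum_{\nu\bmod c,\ \nu^2\equiv mn}e\left(\frac{2\nu}c\right),
\]
where $\epsilon_c$ is $1$ or $i$ according as $c\equiv1$ or $3\pmod 4$. The factor $\epsilon_c(\frac nc)$ is constant for $c\equiv r\pmod L$, and another partial summation gives (ii).
\end{proof}

\section{Estimation of the square integral}\label{sec:3}

Throughout this section put
\[
\Delta=T^{1/2}/N,\qquad\kappa=KT^{-1/4}.
\]
By \eqref{Nrange} we have $T^{-3/4}\le\Delta\le T^{-1/2}$.

\subsection{Counting pairs of orbit points.}
Let $\sigma\in\Gamma_1$ and $\lambda=\lambda_\sigma$. An isometry takes $z$ and $\sigma z$ to $i$ and $\lambda^2i$. Hence there are real linear forms $L_1,L_2$ in $v$, depending on $\sigma$, such that
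\begin{equation}\label{LL}
Q_z=L_1^2+\lambda^{-2}L_2^2,\qquad Q_{\sigma z}=\lambda^{-2}L_1^2+L_2^2,\qquad|\det(L_1,L_2)|=\lambda.
\end{equation}

We use the following standard fact. A convex region of area $A$ containing the origin contains $O(1+A)$ primitive vectors of any lattice of covolume $1$. Indeed, two such vectors which are not proportional span a triangle of area at least $\frac12$.

\begin{lemma}\label{lem:pairs}
Let $Y,\nu>0$ and $0<\eta\le\frac12$. For $g\in G$ let $\Pi(g)$ be the number of pairs of points $x+iy$, $x'+iy'$ of $g\Gamma_1z$ with
\[
x\ll1,\qquad y\asymp Y,\qquad|x-x'|\le\nu Y,\qquad|y/y'-1|\le\eta.
\]
Then
\[
\int_{G/\Gamma_1}\Pi(g)\,dg\ll\frac{1+\nu\eta}Y,\qquad\Pi(1)\ll\frac{1+\nu\eta}Y+\nu^2.
\]
\end{lemma}

\begin{proof}
Write the points as $g\gamma z$ and $g\gamma\sigma z$. By \eqref{dist} we have $\lambda=\lambda_\sigma\ll1+\nu$. The bottom row $v$ of $g\gamma$ satisfies
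\[
Q_z(v)\asymp1/Y,\qquad|Q_{\sigma z}(v)/Q_z(v)-1|\le\eta.
\]
Put $L_1=Q_z^{1/2}\cos\varphi$ and $L_2=\lambda Q_z^{1/2}\sin\varphi$. Then $Q_{\sigma z}/Q_z=\lambda^{-2}\cos^2\varphi+\lambda^2\sin^2\varphi$. For $\lambda\ge2$ this confines $\varphi$ to four arcs of length $O(\eta/\lambda)$, so $v$ lies in four sectors of area $O(\eta/(\lambda Y))$. For the $O(1)$ elements with $\lambda<2$ it lies in an ellipse of area $O(1/Y)$. By Lemma \ref{lem:spacing} the sum of these areas over $\sigma$ is $\ll(1+\nu\eta)/Y$.

In the coordinates $v$ and $x$, the Haar measure of $G$ is a multiple of $dv\,dx$. So the first bound follows by unfolding. If $g=1$, then $v$ is primitive and determines $\gamma$ up to $O(1)$ choices, and we may assume $Y\ll1$. The second bound now follows from the fact stated before the lemma, since there are $O(1+\nu^2)$ elements $\sigma$.
\end{proof}

\subsection{Counting quadruples of orbit points.}
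In this subsection $m$ is a real number with $T^{1/4}\le m\ll T^{1/2}$, and $C\ge1$ is a constant. Given $g\in G$, attach to each $\gamma\in\Gamma_1$ the point
\[
(\xi,b)=\bigl(\re g\gamma z,\ (m\im g\gamma z)^{1/2}\bigr).
\]
Let $\mathcal P_C(g)$ be the family of these points with $|\xi|\le C$ and $1/C\le b\le C$. For a quadruple of points $p_i=(\xi_i,b_i)$ write $\alt\xi=\xi_1+\xi_2-\xi_3-\xi_4$, and define $\alt b$ and $\alt{b\xi}$ with the same signs. Put
\[
E_C(g):=\sum\bigl(1+T\Delta|\alt{b\xi}|\bigr)^{-1/2},
\]
where the sum is over the quadruples from $\mathcal P_C(g)$ satisfying
\begin{equation}\label{Econd}
|\alt\xi|\le C\kappa,\qquad|\alt b|\le CK\bigl(T^{-1}+\Delta|\alt{b\xi}|\bigr).
\end{equation}
Let $S(g)$ be the number of pairs from $\mathcal P_{2C}(g)$ with $|\xi-\xi'|\le\kappa$ and $|b-b'|\le\kappa$. Both $E_C$ and $S$ are functions on $G/\Gamma_1$. Lemma \ref{lem:pairs}, with $Y=1/m$, $\nu=m\kappa$ and $\eta\asymp\kappa$, gives
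\begin{equation}\label{Smean}
\int_{G/\Gamma_1}S(g)\,dg\ll m(1+m\kappa^2)\lesssim T^{1/2}.
\end{equation}

\begin{lemma}\label{lem:count}
Let $\kappa\le D_2\le D_1\ll1$ and $M\ge\kappa$. Consider the quadruples from $\mathcal P_{2C}(g)$ with
\[
\alt\xi\ll\kappa,\quad\alt b\ll\kappa,\quad\alt{b\xi}\ll M,
\]
\[
\kappa+|\xi_3-\xi_1|\asymp D_1,\quad\kappa+|\xi_4-\xi_1|\asymp D_2.
\]
Their number is
\[
\ll\min\left(S(g)^2\,\frac{MD_2}{\kappa^2D_1},\ S(g)\,TD_1D_2\right).
\]
\end{lemma}

\begin{proof}
Divide the plane into squares of side $\kappa$, indexed by $\bj\in\ZZ^2$. Let $q(\bj)$ be the number of points in the square $\bj$, so that $\sum q(\bj)^2\le S(g)$. The points $p_1,p_3,p_4,p_2$ lie in squares
\[
\bj,\qquad\bj+\bs,\qquad\bj+\bs',\qquad\bj+\bs+\bs'+\be,
\]
where $\be=O(1)$. Writing $\bs=(s_1,s_2)$ and $\bs'=(s_1',s_2')$, we have $1+|s_1|\asymp D_1/\kappa$, $s_1'\ll D_2/\kappa$ and
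\[
\alt{b\xi}=\kappa^2(s_1s_2'+s_2s_1')+O(\kappa).
\]
Given $\bs$ and $s_1'$, there are $O(M/(\kappa D_1))$ possible values of $s_2'$. This follows from the last formula if $s_1\ne0$, and from $s_2'\ll1/\kappa$ if $s_1=0$. Thus each $\bs$ admits $O(MD_2/(\kappa^2D_1))$ vectors $\bs'$. The product of the four values of $q$ is at most
\[
q(\bj)^2q(\bj+\bs)^2+q(\bj+\bs')^2q(\bj+\bs'+\bs+\be)^2.
\]
Summing over $\bj$, then over $\bs'$, and then over $\bs$ and $\be$, we get the first bound.

For the second bound fix $p_1$ and $p_3$. The square of $p_4$ determines that of $p_2$ up to $O(1)$ choices, and conversely. So the number of pairs $p_4,p_2$ is $\ll\sum q(\bj)^2$, summed over the squares at horizontal distance $O(D_2)$ from $p_1$ or from $p_3$. By Lemma \ref{lem:spacing}, a vertical strip of width $O(D_i)$ contains $O(T^{1/2}D_i)$ of our points. Hence a given square occurs for $O(TD_1D_2)$ pairs $p_1,p_3$.
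\end{proof}

\subsection{Averaging along the opposite horocycle flow.}

\begin{lemma}\label{lem:flow}
For every $g\in G$ we have
\[
\frac1\kappa\int_{-\kappa}^\kappa E_C(\nb_ug)\,du\lesssim T^{1/8}\bigl(S(g)+T^{1/2}\bigr)^2.
\]
\end{lemma}

\begin{proof}
Put $S_*=S(g)+T^{1/2}$. Consider a quadruple of elements of $\Gamma_1$ which contributes to $E_C(\nb_ug)$ for some $|u|\le\kappa$, and let $(\xi_i,b_i)$ be its points for $u=0$. They lie in $\mathcal P_{2C}(g)$, and $\alt\xi,\alt b\ll\kappa$. By symmetry we may assume that $|\xi_3-\xi_1|\ge|\xi_4-\xi_1|$. Fix dyadic sizes $D_1,D_2$ as in Lemma \ref{lem:count}. There are $O(\log^2T)$ choices for them.

The imaginary parts of the points are $O(T^{-1/4})$. So after applying $\nb_u$ their coordinates become $\xi_i(u)+O(KT^{-3/4})$ and $b_i(u)+O(K^2T^{-1})$, where
\[
\xi_i(u)=\frac{\xi_i}{1+u\xi_i},\qquad b_i(u)=\frac{b_i}{1+u\xi_i}.
\]
Let $f(u)=\alt{b(u)}$. This is a rational function of bounded degree, and
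\[
f'(u)=-\alt{b(u)\xi(u)},\qquad f''(u)=2\alt{b(u)\xi(u)^2}.
\]
The contribution of the quadruple to $E_C(\nb_ug)$ is $O(J(u))$, where
\[
J(u)=(1+T\Delta|f'(u)|)^{-1/2}\quad\text{if}\quad|f(u)|\le C_1K^2(T^{-1}+\Delta|f'(u)|),
\]
and $J(u)=0$ otherwise. Here $C_1$ is a suitable constant. Write $\bar J=\kappa^{-1}\int_{-\kappa}^\kappa J$.

For $B>0$, the set where $B\le|f'|\le2B$ consists of $O(1)$ intervals. On these, $J$ is nonzero on a set of measure $\lesssim(T^{-1}+\Delta B)/B$. Summing dyadically and using $\Delta\le T^{-1/2}$, we obtain
\begin{equation}\label{Jint}
\int_{|u|\le\kappa,\ |f'(u)|\ge B}J(u)\,du\lesssim(TB)^{-1}+T^{-3/4}B^{-1/2}.
\end{equation}
Let $C_2$ be a large constant. We distinguish two cases.

\emph{Case 1: $|\alt{b\xi}|\ge C_2\kappa$.} Suppose that $|\alt{b\xi}|$ has dyadic size $M$, so $M\ll1$. Since $f''\ll1$, we have $|f'(u)|\asymp M$ for $|u|\le\kappa$. Then \eqref{Jint} gives $\bar J\lesssim T^{-1/2}M^{-1/2}$. By Lemma \ref{lem:count} there are $O(S_*^2MT^{1/2})$ such quadruples. Hence this case contributes $\lesssim S_*^2$.

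\emph{Case 2: $|\alt{b\xi}|<C_2\kappa$.} The geometric mean of the two bounds in Lemma \ref{lem:count} shows that the number of quadruples is
\[
\ll\bigl(S_*^2T^{1/4}D_2/D_1\bigr)^{1/2}\bigl(S_*^2T^{1/2}D_1D_2\bigr)^{1/2}=S_*^2T^{3/8}D_2.
\]
It is therefore enough to prove that
\begin{equation}\label{Jbar}
\bar J\lesssim T^{-1/4}/D_2.
\end{equation}
This is trivial if $|\xi_4-\xi_1|\le C_2\kappa$, so assume the contrary. We have
\[
\xi_2-\xi_3=\xi_4-\xi_1+O(\kappa),\qquad\xi_2-\xi_4=\xi_3-\xi_1+O(\kappa).
\]
Thus $(\xi_1-\xi_3)(\xi_1-\xi_4)$ and $(\xi_2-\xi_3)(\xi_2-\xi_4)$ have the same sign, and both are $\gg D_2^2$ in absolute value. The same holds for the $\xi_i(u)$, because
\[
\xi_i(u)-\xi_j(u)=\frac{\xi_i-\xi_j}{(1+u\xi_i)(1+u\xi_j)}.
\]
With all functions evaluated at $u$, we have the identity
\[
\tfrac12f''+(\xi_3+\xi_4)f'+\xi_3\xi_4f=b_1(\xi_1-\xi_3)(\xi_1-\xi_4)+b_2(\xi_2-\xi_3)(\xi_2-\xi_4).
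\]
Hence $|f|+|f'|+|f''|\gg D_2^2\ge K^2T^{-1/2}$. Where $J\ne0$, the term $|f|$ is $o(D_2^2+|f'|)$ and can be dropped.

Take $B=D_2T^{-1/2}$, which is $o(D_2^2)$. At points where $J\ne0$ and $|f'|\le B$ we then have $|f''|\gg D_2^2$. These points lie in $O(1)$ intervals of length $O(B/D_2^2)=O(T^{-1/2}/D_2)$. By \eqref{Jint} the remaining points also contribute $\lesssim T^{-1/2}/D_2$ to $\int J$. This proves \eqref{Jbar}.
\end{proof}

\begin{lemma}\label{lem:horo}
Let $w>0$ and $g_t=\ba_{1/w}\nn_{-t}$. Then
\[
\int_0^1E_C(g_t)^{1/2}dt\lesssim(1+w/\Delta)\,T^{9/16}.
\]
\end{lemma}

\begin{proof}
Let $1\le s\le2$ and $|u|\le\Delta$. The map $\ba_s$ multiplies $\alt\xi$, $\alt b$ and $\alt{b\xi}$ by factors $\asymp1$. The map $\nb_u$ changes $\alt\xi$ and $\alt{b\xi}$ by $O(\Delta)$, and it changes $\alt b$ by $-u\alt{b\xi}+O(\Delta^2)$. As $\Delta^2\le1/T$, it follows that
\begin{equation}\label{stable}
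E_C(g)\ll E_{C'}(\nb_u\ba_sg)
\end{equation}
with a larger constant $C'$.

Let $u_0=\min(w,\Delta)$. Consider the set of the elements $\nb_u\ba_s\nn_{-t}$ with $|u|\le u_0$, $1/w\le s\le2/w$ and $0\le t<1$. In these coordinates the Haar measure is a multiple of $du\,ds\,dt$. The first column $(s^{1/2},us^{1/2})$ of such an element lies in a triangle of area $2u_0/w\le2$ with a vertex at the origin. Within a coset $g\Gamma_1$ this column is a primitive vector of the lattice $g\ZZ^2$, and it determines the element. Hence our set meets each coset $O(1)$ times, and \eqref{stable} gives
\[
\frac{u_0}w\int_0^1E_C(g_t)^{1/2}dt\ll\int_{G/\Gamma_1}E_{C'}(g)^{1/2}dg.
\]
By the invariance of $dg$ and Cauchy's inequality, the right-hand side is at most
\[
\int_{G/\Gamma_1}\left(\frac1{2\kappa}\int_{-\kappa}^\kappa E_{C'}(\nb_ug)\,du\right)^{1/2}dg.
\]
This is $\lesssim T^{1/16+1/2}$ by Lemma \ref{lem:flow} and \eqref{Smean}, both applied with $C'$.
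\end{proof}

\subsection{A bilinear sum over the orbit.}

\begin{lemma}\label{lem:bilinear}
Let $NT^{-1/4}\le n\ll N$, $0<\delta\le T^2/n$ and $Y=\delta/n$. Write $b_\gamma=(y_\gamma/Y)^{1/2}$. Let $\alpha_\gamma,\alpha'_\gamma$ $(\gamma\in\Gamma_1)$ be complex numbers of modulus at most $1$, invariant under $\gamma\mapsto\nn_h\gamma$. Let $V$ be a smooth function with bounded derivatives of every order, supported in a fixed compact subset of $(0,\infty)^2\times(\RR\setminus\{0\})$. For either sign put
\[
\mathcal B=\sum_{\substack{\gamma,\gamma'\in\Gamma_1\\0\le x_\gamma<h}}\alpha_\gamma\alpha'_{\gamma'}V\left(b_\gamma,b_{\gamma'},\frac{x_\gamma-x_{\gamma'}}\delta\right)e\left(\frac{T\delta(b_\gamma\pm b_{\gamma'})}{x_\gamma-x_{\gamma'}}\right).
\]
Then
\[
\delta\mathcal B\lesssim(1+\delta)^{1/2}(nN)^{3/4}T^{13/32}.
\]
\end{lemma}

\begin{proof}
Put $w=\delta\Delta$ and $m=n\Delta=w/Y$. Then $T^{1/4}\le m\ll T^{1/2}$. By periodicity,
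\begin{equation}\label{windows}
\mathcal B=\frac1w\int_0^h\mathcal B_t\,dt,
\end{equation}
where $\mathcal B_t$ is the same sum with the condition $t\le x_\gamma<t+w$ in place of $0\le x_\gamma<h$.

Fix $t$ and write $x_\gamma=t+w\xi$, $b_\gamma=b$. Then $(\xi,b)$ is the point attached to $\gamma$ and $g_t$, and it lies in $\mathcal P_C(g_t)$ for a suitable $C$. To $\gamma'$ we attach
\[
\theta=\frac\delta{t-x_{\gamma'}},\qquad\tau=\mp\theta^2b_{\gamma'},
\]
so that $|\theta|\asymp|\tau|\asymp1$. The phase equals
\[
\frac{T\theta(b\pm b_{\gamma'})}{1+\Delta\theta\xi}
=\pm T\theta b_{\gamma'}+T(\theta b-\Delta\theta^2b\xi+\Delta\tau\xi)+T\Delta^2\frac{\theta^3\xi^2(b\pm b_{\gamma'})}{1+\Delta\theta\xi}.
\]
The first term does not depend on $\gamma$. The exponential of the last term can be absorbed in the smooth weight, because $T\Delta^2\le1$. Hence $|\mathcal B_t|\le\sum_{\gamma'}|Z(\theta,\tau)|$, where
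\begin{equation}\label{Zdef}
Z(\theta,\tau)=\sum_{t\le x_\gamma<t+w}\alpha_\gamma V_1(\xi,b,\theta,\tau)\,e\bigl(T(\theta b-\Delta\theta^2b\xi+\Delta\tau\xi)\bigr).
\end{equation}
Here $V_1$ has bounded derivatives and vanishes unless $b\asymp|\theta|\asymp|\tau|\asymp1$.

We first show that any sum of the form \eqref{Zdef} satisfies
\begin{equation}\label{fourth}
\iint|Z|^4d\theta\,d\tau\ll1+E_C(g_t).
\end{equation}
On expanding the fourth power, each quadruple gives an integral with a smooth weight and the phase
\[
T\bigl(\theta\alt b-\Delta\theta^2\alt{b\xi}+\Delta\tau\alt\xi\bigr).
\]
Since $T\Delta\kappa\ge K$, partial integration in $\tau$ and in $\theta$ shows that this integral is negligible unless \eqref{Econd} holds. In all cases it is $\ll(1+T\Delta|\alt{b\xi}|)^{-1/2}$ by the second derivative test in $\theta$. This proves \eqref{fourth}.

Divide the $(\theta,\tau)$-plane into cells with sides $1/T$ and $1/(T\Delta)$. For $i,j\in\{0,1\}$ the function $T^{-i}(T\Delta)^{-j}\partial_\theta^i\partial_\tau^jZ$ is again of the form \eqref{Zdef}. The maximum of $|Z|$ on a cell is bounded by the sum of the mean absolute values of these four functions on that cell. So \eqref{fourth} implies
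\begin{equation}\label{cells}
\sum_{\text{cells}}\max|Z|^4\ll T^2\Delta\,(1+E_C(g_t)).
\end{equation}

The relevant $\gamma'$ satisfy $x_{\gamma'}-t\ll\delta$ and $y_{\gamma'}\asymp Y$. There are $O(n)$ of them by Lemma \ref{lem:spacing}. Let $\Pi_t$ be the number of pairs of them lying in the same cell. For such a pair the real parts differ by $O(\delta/T)$, and the ratio of the imaginary parts is $1+O(1/(T\Delta))$. Apply periodicity and the second bound of Lemma \ref{lem:pairs}, with $\nu\asymp n/T$ and $\eta\asymp1/(T\Delta)$. We get
\begin{equation}\label{second}
\int_0^h\Pi_t\,dt\ll\frac\delta Y\left(1+\frac n{T^2\Delta}\right)+\frac{\delta n^2}{T^2}\ll n,
\end{equation}
where we used $nN\ll T^{5/2}$ and $\delta n\le T^2$.

H\"older's inequality over the cells and \eqref{cells} give
\[
\mathcal B_t\ll n^{1/2}\,\Pi_t^{1/4}\,(T^2\Delta)^{1/4}(1+E_C(g_t))^{1/4}.
\]
Insert this in \eqref{windows} and apply H\"older's inequality in $t$. By \eqref{second} and Lemma \ref{lem:horo}, in which $w/\Delta=\delta$, we obtain
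\[
\delta\mathcal B\lesssim\Delta^{-1}n^{3/4}(T^2\Delta)^{1/4}(1+\delta)^{1/2}T^{9/32}.
\]
Since $\Delta=T^{1/2}/N$, this is the assertion.
\end{proof}

\subsection{Poisson summation over the bottom rows.}
Define the even function
\[
\mathcal A(t)=\hat\psi(t/T)e(-t)+\hat\psi(-t/T)e(t).
\]
It vanishes unless $T\le|t|\le4T$, and $\mathcal A,\mathcal A'\ll1$. Given $\sigma$ and $k\in\ZZ^2$, define the real numbers $k_1,k_2$ by the identity $k\cdot v=k_1L_1(v)+k_2L_2(v)$, with $L_1,L_2$ as in \eqref{LL}.

\begin{lemma}\label{lem:poisson}
We have $\mathcal V-\mathcal V^*\lesssim X/T$, where
\[
\mathcal V^*=\sum_{\sigma\in\Gamma,\ \lambda_\sigma>X^{1/4}}\frac X{T^2\lambda_\sigma}\Phi\left(\frac{\lambda_\sigma}N\right)\sum_{0\ne k\in\ZZ^2}\mathcal A(Rk_1)\mathcal A(Rk_2).
\]
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_\sigma$. In a nonzero term of \eqref{Vdef}, both $Q_z(v)$ and $Q_{\sigma z}(v)$ are $X(1+O(K/T))$. So the $O(1)$ elements with $\lambda<2$ contribute $\lesssim X/T+R\ll X/T$.

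Let $\lambda\ge2$. Solving \eqref{LL} for $L_1^2$ and $L_2^2$, we get
\begin{equation}\label{paral}
|L_i(v)|=R(1+\lambda^{-2})^{-1/2}+O(KR/T)\qquad(i=1,2).
\end{equation}
This defines four parallelograms of area $\lesssim X/(T^2\lambda)$ and diameter $\lesssim R/T$. The number of lattice points in them is therefore
\begin{equation}\label{trivcount}
\lesssim\frac X{T^2\lambda}+\frac RT.
\end{equation}
By Lemma \ref{lem:spacing}, the range $2\le\lambda\le X^{1/4}$ contributes $\lesssim X^{5/4}/T^2+X/T\ll X/T$.

Now let $\lambda>X^{1/4}$, so that $\lambda^{-2}=o(1/T)$. In the parallelograms \eqref{paral}, the formulas \eqref{dist} and \eqref{LL} give
\[
HD(\sigma,v)=\frac\lambda N\bigl(1+O(K/T)\bigr),
\]
\[
Q_z(v)^{1/2}=|L_1(v)|+O(R\lambda^{-2}),\qquad Q_{\sigma z}(v)^{1/2}=|L_2(v)|+O(R\lambda^{-2}).
\]
In particular, only $\lambda\ll N$ occurs. Put $\Psi^*(r)=\Psi(r)+\Psi(-r)$, and replace the summand in \eqref{Vdef} by
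\[
\Phi(\lambda/N)\Psi^*(L_1(v))\Psi^*(L_2(v)).
\]
The new terms outside the parallelograms have a negligible sum. Inside them each term changes by $\lesssim T^{-1}+T\lambda^{-2}$. By \eqref{trivcount} and Lemma \ref{lem:spacing} the total error is
\[
\lesssim\frac{XN}{T^3}+\frac{N^2R}{T^2}+\frac{X^{3/4}}T+R\ll\frac XT.
\]
Here we used $N\le T^2$ and $N^2\le X^{38/51}\le RT$.

The Fourier transform of $\Psi^*$ at $t$ is $(R/T)\mathcal A(Rt)$, and $|\det(L_1,L_2)|=\lambda$. The Poisson formula in $v$ now gives $\mathcal V^*$, since $\mathcal A(0)=0$.
\end{proof}

\subsection{Completion of the proof.}

\begin{proof}[Proof of Proposition \ref{prop}]
By Lemma \ref{lem:poisson} it remains to show that $\mathcal V^*\lesssim X/T$.

For each pair $\pm k$ of nonzero vectors there are a unique integer $\ell\ge1$ and a unique $\gamma\in\Gamma_\infty\backslash\Gamma_1$ such that $\pm k\cdot v$ is $\ell$ times the first coordinate of $v\gamma^{-1}$. Write $\gamma'=\gamma\sigma$, $\gamma z=x+iy$, $\gamma'z=x'+iy'$ and $\lambda=\lambda_\sigma$.

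We have $Q_z(v)=Q_{\gamma z}(v\gamma^{-1})$, and the maximum of $c^2/Q_{x+iy}(c,d)$ is $1/y$. So the maximum of $(k\cdot v)^2/Q_z(v)$ is $\ell^2/y$. We can also compute this maximum from \eqref{LL}. Doing the same for $Q_{\sigma z}$, we find that
\begin{equation}\label{dual}
\frac{\ell^2}y=k_1^2+\lambda^2k_2^2,\qquad\frac{\ell^2}{y'}=\lambda^2k_1^2+k_2^2.
\end{equation}

Use a smooth dyadic partition of unity to restrict to $\lambda\asymp n$, where $X^{1/4}\ll n\ll N$. Let $\mathcal V^*_{n,\ell}$ be the part of $\mathcal V^*$ with given $n$ and $\ell$, and put
\[
\delta=\frac{\ell^2X}{T^2n},\qquad Y=\frac\delta n.
\]
In a nonzero term we have $|k_1|\asymp|k_2|\asymp T/R$. Hence \eqref{dual} and \eqref{dist} imply
\begin{equation}\label{support}
y\asymp y'\asymp Y,\qquad|x-x'|\asymp\delta.
\end{equation}
By Lemma \ref{lem:spacing} there is no such pair unless $Y\ll1$, and then there are $O(n/Y)$ of them modulo $\Gamma_\infty$. Each term is $\ll X/(T^2n)=\delta/\ell^2$. Therefore
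\begin{equation}\label{trivial}
\mathcal V^*_{n,\ell}\ll n^2/\ell^2.
\end{equation}
The parts with $n<NT^{-1/4}$ or $\ell>T^{1/4}$ thus contribute $\ll N^2T^{-1/4}$. This is admissible, since $N^2T^{3/4}\le X^{50/51}$ by \eqref{range}.

Assume from now on that $n\ge NT^{-1/4}$ and $\ell\le T^{1/4}$. Then $n\ge X^{35/136}$, so the condition $\lambda>X^{1/4}$ holds automatically. Put $b=(y/Y)^{1/2}$ and $b'=(y'/Y)^{1/2}$. Whenever \eqref{support} holds, \eqref{dist} gives $\lambda\asymp n$, and \eqref{dual} gives $|k_1|\asymp|k_2|$. The same two formulas, together with $\ell R\sqrt Y=T\delta$, then show that up to factors $1+O(n^{-2})$ we have
\begin{equation}\label{approx}
\frac\lambda n\approx\frac{|x-x'|}{\delta bb'},\qquad R|k_1|\approx\frac{T\delta b}{|x-x'|},\qquad R|k_2|\approx\frac{T\delta b'}{|x-x'|}.
\end{equation}
Substitute the right-hand sides of \eqref{approx} in $\mathcal V^*_{n,\ell}$. The new summand also vanishes unless \eqref{support} holds, and each term changes by $O(Tn^{-2}\delta/\ell^2)$. As in \eqref{trivial}, the total change is $O(T/\ell^2)$. Summed over $n$ and $\ell$, this is $\lesssim T\le X/T$.

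We now replace the sum over $\gamma\in\Gamma_\infty\backslash\Gamma_1$ by $1/h$ times the sum over $0\le x_\gamma<h$. The condition $\sigma\in\Gamma$ says that $\gamma$ and $\gamma'$ lie in the same coset in $\Gamma_1/\Gamma$. We fix this coset and take its indicator function for $\alpha$ and $\alpha'$. Finally we fix the sign of $x-x'$ and expand the two factors $\mathcal A$. The sum becomes $\delta/\ell^2$ times a combination of $O(1)$ sums $\mathcal B$ of the type in Lemma \ref{lem:bilinear} and their complex conjugates.

By \eqref{Nrange} we have $\delta\le\ell^2N/n$. In particular $\delta n\le T^{1/2}N\le T^2$, so Lemma \ref{lem:bilinear} applies. It bounds our sum by
\[
\lesssim\frac1{\ell^2}\left(\frac{\ell^2N}n\right)^{1/2}(nN)^{3/4}T^{13/32}\ll\frac1\ell\,N^{3/2}T^{13/32}.
\]
Summation over $\ell$ and over the dyadic values of $n$ costs $O(\log^2X)$. Finally,
\[
N^{3/2}T^{13/32}=\frac XT\cdot X^{1/34}T^{-3/32}\le\frac XT,
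\]
because $T\ge X^{16/51}$. This proves Proposition \ref{prop}, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
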